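\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\GG}{\mathcal G}
\newcommand{\PP}{\mathcal P}

\title{A combinatorial model for the Chabauty space of $\PSL_2(\RR)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

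\begin{document}
\maketitle

\begin{abstract}
We describe, up to homeomorphism, the Chabauty space $\Sub(G)$ of all closed subgroups of $G=\PSL_2(\RR)$. The description is in terms of diagrams, which are countable families of paired arcs on a circle together with some labels.

More specifically, we show that recording the visual angles and the pairing of the sides of the Dirichlet polygon gives a bijection from the set of all Fuchsian groups, finitely generated or not, onto the set of diagrams that avoid two obvious obstructions. We then read off from the diagrams which sequences of groups converge and what their limits are, including the non-discrete limits. There are three applications. The closure of the space of lattices of any fixed type is a finite simplicial complex. A Fuchsian group has arbitrarily small connected neighborhoods in $\Sub(G)$ if and only if it has no parabolic elements. Finally, the closure of the space of groups uniformizing plane domains is a Hilbert cube.
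\end{abstract}

\section{Introduction}

Given a locally compact second countable group $G$, write $\Sub(G)$ for its set of closed subgroups. In the \emph{Chabauty topology} \cite{Ch}, a sequence $H_i$ converges to $H$ when every element of $H$ is a limit of elements $h_i\in H_i$, and no other element of $G$ is an accumulation point of such a sequence. The resulting space is compact and metrizable. It is where geometric limits of hyperbolic manifolds are taken and where invariant random subgroups live, but there are few groups for which one can say what it is. The space $\Sub(\RR)$ is an interval, Pourezza--Hubbard \cite{PH} proved that $\Sub(\RR^2)$ is a $4$-sphere, and Bridson--de la Harpe--Kleptsyn \cite{BHK} treated the Heisenberg group. For $\RR^n$ there are partial results of Kloeckner \cite{Kl}. We know of no earlier description of $\Sub(G)$ up to homeomorphism for a noncompact simple Lie group.

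\medskip

For the rest of the paper, $G=\PSL_2(\RR)$. Here $\Sub(G)$ is infinite dimensional, and contains every oriented hyperbolic $2$-orbifold, of finite or infinite type, with every choice of unit base vector. Baik--Clavier \cite{BC} described the closure of the cyclic groups. Biringer--Lazarovich--Leitner \cite{BLL} began a study of the whole space, concentrating on the elementary groups and on the spaces $\Sub_S(G)$ of lattices with a given quotient orbifold $S$. Warakkagun \cite{W2} proved that the torsion-free discrete groups form a path connected set. Our aim is to put a single system of coordinates on all the discrete groups, and to express the topology of $\Sub(G)$ in these coordinates.

Fix a point $o\in\HH^2$, let $\Gamma<G$ be discrete, and look at the Dirichlet polygon of $\Gamma$ from $o$. Each side occupies an arc in the circle of directions, and paired sides occupy arcs of equal length. Sometimes finitely many pairs close up into a cycle around a vertex, possibly an ideal one. We label the cycle by the order $1,2,\ldots,\infty$ of the stabilizer of that vertex. The paired arcs and the labels make up the \emph{diagram} $\Delta(\Gamma)$. No distances are recorded.

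\begin{named}{Theorem \ref{thm: classification}}[Informal version]
The map $\Gamma\mapsto\Delta(\Gamma)$ is a bijection from the set of all discrete subgroups of $G$ onto the set of admissible diagrams. A diagram is admissible unless it is a finite diagram describing a non-hyperbolic orbifold, or has two arcs of length at least $\pi-\pi/n$ folded together at a cone point of order $n$.
\end{named}

So, the arcs of an infinite diagram can be arranged and paired in any pattern at all. There is no condition to check for discreteness or completeness, in contrast with Fenchel--Nielsen coordinates in infinite type.

The theorem is in the tradition of the cell decompositions of Harer \cite{Har}, Penner \cite{Pe}, Bowditch--Epstein \cite{BE} and N\"a\"at\"anen--Penner \cite{NP}, each of which deals with one surface of finite type. For cocompact $\Gamma$, the lengths of our arcs are the intersection angles of the Delaunay circles of the orbit $\Gamma o$, and that case is contained in the circle pattern theorems of Leibon \cite{Le} and Bobenko--Springborn \cite{BS}. We take our trigonometry from \cite{BS}. Existence and rigidity for infinite circle patterns are usually delicate, see \cite{He,GYZ}. What makes the present problem tractable is that the angles have finite sum. This forces the vertices of the polygon to escape to infinity, and their escape yields both a maximum principle and completeness.

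\subsection{Chabauty limits in coordinates}

Diagrams converge when their arcs converge or shrink away, and the labels follow a collapsing rule like the one used to compactify ribbon graph complexes \cite{Ko,Lo}. Every sequence of diagrams has a convergent subsequence, but the limit need not be admissible. Our second theorem accounts for all the possibilities.

\begin{named}{Theorem \ref{thm: limits}}[Informal version]
Let $\Gamma_i$ be discrete groups in which $o$ has trivial stabilizer, and suppose that $\Delta(\Gamma_i)\to\Delta$.
\begin{enumerate}
\item If $\Delta$ is admissible, then $\Gamma_i$ converges to the group with diagram $\Delta$.
\item If $\Delta$ fails to be admissible only because a fold of order $n$ has length exactly $\pi-\pi/n$, then $\Gamma_i$ converges to the group whose diagram is obtained by deleting that fold.
\item Otherwise $\Delta$ describes a flat cylinder or its quotient by a half-turn. The limits of $(\Gamma_i)$ are then non-discrete, and are given by explicit formulas in the lengths of the arcs.
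\end{enumerate}
\end{named}

The groups in the theorem are dense in $\Sub(G)$, apart from an annulus of subgroups of Borel subgroups and the isolated point $G$. The two theorems therefore give a complete model of $\Sub(G)$, see Corollary \ref{cor: model}.

\subsection{Consequences for the topology of $\Sub(G)$}

A large part of \cite{BLL} is devoted to showing, by grafting, that $\partial\Sub_S(G):=\overline{\Sub_S(G)}\setminus\Sub_S(G)$ is a neighborhood deformation retract in $\overline{\Sub_S(G)}$. The existence of such a retraction also follows from our first application.

\begin{named}{Theorem \ref{thm: triangulation}}
For every orientable hyperbolizable $2$-orbifold $S$ of finite type, $\overline{\Sub_S(G)}$ is homeomorphic to a finite simplicial complex, with $\partial\Sub_S(G)$ a subcomplex.
\end{named}

Warakkagun \cite{W1} showed that the space of pointed hyperbolic surfaces is weakly locally connected at $\HH^2$ and at surfaces of the first kind. With diagrams we can treat every Fuchsian group.

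\begin{named}{Theorem \ref{thm: local}}
A discrete group has arbitrarily small connected neighborhoods in $\Sub(G)$ if and only if it contains no parabolic element. The subspace of torsion-free discrete groups is locally path connected.
\end{named}

In particular, $\Sub(G)$ is too wild locally to be a familiar space. Its genus zero part, however, is one. Recall that the hyperbolic surfaces of genus zero are the hyperbolic plane domains.

\begin{named}{Theorem \ref{thm: cube}}
The closure in $\Sub(G)$ of the set of torsion-free discrete groups whose quotient has genus zero is homeomorphic to the Hilbert cube.
\end{named}

The last two results rely on \emph{erosion}, a deformation that eats a diagram away from its ideal ends. We make no claim about the analogue of Theorem \ref{thm: cube} in positive genus, where erosion is not continuous in the diagram.

\subsection{Outline}
Section \ref{sec: diagrams} is combinatorial, and introduces diagrams and their limits. We classify discrete groups in \S\ref{sec: groups} and identify Chabauty limits in \S\ref{sec: limits}. The three applications occupy \S\ref{sec: triangulation}, \S\ref{sec: local} and \S\ref{sec: planar}. An appendix contains the trigonometry of non-discrete limits, which is used in \S\ref{sec: limits}.

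\section{The space of diagrams}\label{sec: diagrams}

\subsection{Edges, cycles and labels}

For an integer $m\geq1$, let $C_m=\RR/\frac{2\pi}{m}\ZZ$. An \emph{arc} is a nonempty open interval $I\subset C_m$, with initial point $I^-$ and terminal point $I^+$. An \emph{edge} is an unordered pair $e=\{I,\bar I\}$ of disjoint arcs with the same length $\theta_e$, which we picture as glued by an orientation reversing isometry. The gluing matches $I^+$ with $\bar I^-$, and we call this the \emph{end} $[I]$ of $e$. The other end is $[\bar I]$.

Let $E$ be a set of edges whose arcs are all disjoint, so that $E$ is countable and $\sum_e\theta_e\leq\pi/m$. A \emph{cycle} is a cyclically ordered set $v=([I_1],\ldots,[I_k])$ of distinct ends such that $I_j^+=\bar I_{j+1}^-$ for all $j$. These $k$ points of $C_m$ are the \emph{corners} of $v$, and $k(v):=k$ is its \emph{valence}. An end lies in at most one cycle. A cycle of valence $1$ is a \emph{leaf}.

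\begin{definition}[Diagrams]
A \emph{diagram} $\Delta$ on $C_m$ is a set $E$ as above, possibly empty, with a label $n(v)\in\{1,2,\ldots,\infty\}$ on each cycle, such that $n(v)\geq2$ whenever $k(v)\leq2$. A cycle is a \emph{cusp} if its label is $\infty$, and a \emph{vertex} otherwise. A vertex with label at least $2$ is a \emph{cone point}. An end that is not in a vertex is \emph{ideal}.
\end{definition}

The condition on labels implies that
\begin{equation}\label{eq: sixth}
\frac{k(v)}2-\frac1{n(v)}\geq\frac{k(v)}6,\quad\text{unless $v$ is a leaf labelled $2$, when the left side is }0.
\end{equation}
Gluing the arcs in pairs and adding in the vertices gives a locally finite metric graph $\GG(\Delta)$, in which ideal ends are left open. Call $\Delta$ \emph{full} if $E$ is finite and $\sum_e\theta_e=\pi/m$. If $\GG(\Delta)$ has a compact component, the closures of its arcs form an open and closed subset of $C_m$. In that case $\Delta$ is full and the component is all of $\GG(\Delta)$. The \emph{Euler characteristic} of a full diagram is
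\[\chi(\Delta)=\frac1m-|E|+\sum_v\frac1{n(v)}.\]

\subsection{Admissibility}

\begin{definition}[Admissible diagrams]
A diagram is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] If it is full, then its Euler characteristic is negative.
\item[(A2)] If an edge $e$ ends in a leaf with finite label $n$, then $\theta_e<\pi-\pi/n$.
\end{enumerate}
\end{definition}

By (A1), every edge of an admissible diagram has $\theta_e<\pi$. The two conditions also imply all the inequalities required in \cite{BS}.

\begin{lemma}\label{lem: inequalities}
Let $W$ be a finite nonempty set of vertices of an admissible diagram, and let $E(W)$ be the set of edges with an end in $W$. Then
\[\sum_{v\in W}\frac{\pi}{n(v)}<\sum_{e\in E(W)}(\pi-\theta_e).\]
\end{lemma}

\begin{proof}
We may assume that $W$ spans a connected subgraph. Let $b$ be its first Betti number, and let $d$ be the number of edges with exactly one end in $W$. We must show that $\sum_{E(W)}\theta_e<\pi c$, where
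\[c:=|E(W)|-\sum_{v\in W}\frac1{n(v)}=b+d-1+\sum_{v\in W}\Big(1-\frac1{n(v)}\Big).\]
If $d=0$, the subgraph is a compact component and the inequality is (A1). If $c\geq1$, the inequality can only fail when $c=1$ and $\sum_{E(W)}\theta_e=\pi$. The diagram is then full with $\chi\geq1-c=0$, which is excluded. In the remaining case $d=1$, $b=0$, and $W$ has at most one cone point. The valences in $W$ sum to $2|W|-1$, and all but one are at least $3$. So $W$ is a single leaf, and the inequality is (A2).
\end{proof}

\subsection{Convergence}

In this subsection all diagrams are on $C_1$. A \emph{simple tree} is a compact subtree of $\GG(\Delta)$, made of vertices and whole edges, that contains at most one cone point. A single vertex is allowed. Its \emph{label} is the largest label of its vertices. Its \emph{outgoing ends} are the ends at its vertices that do not belong to its edges. Edges are topologized by the endpoints of their arcs, and a limit of edges must have positive length.

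\begin{definition}[Convergence of diagrams]
We write $\Delta_i\to\Delta$ if the following hold.
\begin{enumerate}
\item[(C1)] Every edge of $\Delta$ is a limit of edges of the $\Delta_i$, and every subsequential limit of edges of the $\Delta_i$ is an edge of $\Delta$.
\item[(C2)] For each cycle $v$ of $\Delta$ we have $n_i(v)\to n(v)$. Here, if the ends of $\Delta_i$ that approximate those of $v$ are exactly the outgoing ends of a simple tree, $n_i(v)$ is the label of that tree. Otherwise $n_i(v)=\infty$.
\end{enumerate}
\end{definition}

For large $i$ the approximating ends are unique, and they determine the tree if there is one. Walking around the tree shows that its arcs fill the short intervals near the corners of $v$, so its length tends to zero. Informally, a shrinking tree with at most one cone point of bounded order becomes a vertex, and anything else that shrinks to a cycle becomes a cusp.

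\begin{lemma}\label{lem: compactness}
Limits of diagrams are unique, and every sequence has a convergent subsequence. If $\Delta_i\to\Delta$ and $\Delta$ is admissible, then $\Delta_i$ is admissible for large $i$.
\end{lemma}

\begin{proof}
Uniqueness is clear. The edges of length at least $\epsilon$ form a compact space, and a diagram has at most $\pi/\epsilon$ of them. A diagonal argument gives (C1), and a second one makes all the $n_i(v)$ converge. The limiting labels are allowed, since a simple tree labelled $1$ has at least three outgoing ends.

If infinitely many $\Delta_i$ violate (A2), then $\Delta$ has a leaf with label $n$ whose edge has length at least $\pi-\pi/n$. This violates (A2), or (A1) if $n=\infty$. Suppose next that infinitely many $\Delta_i$ are full with $\chi\geq0$. Since $\chi=1-\sum_v(k(v)/2-1/n(v))$, they have boundedly many edges by \eqref{eq: sixth}. So $\Delta$ is full, and along a subsequence it arises by collapsing connected subgraphs, in which we count cusps as nodes. Such a subgraph contributes $1/n$ to $\chi(\Delta_i)$ if it is a simple tree labelled $n$, and at most $0$ otherwise. Hence $\chi(\Delta)\geq0$.
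\end{proof}

\section{Discrete groups and their diagrams}\label{sec: groups}

We use the disk model with $o=0$, and identify the circle of directions at $o$ with $C_1$. See \cite[Ch.~9]{Be} for background on Dirichlet polygons.

\subsection{The diagram of a group}

Let $\Gamma<G$ be discrete, let $m$ be the order of the stabilizer $\Gamma_o$, and set
\[D=\{x\in\HH^2 : d(x,o)\leq d(x,\gamma o)\text{ for all }\gamma\in\Gamma\}.\]
The convex \emph{tiles} $\gamma D$ form a locally finite tessellation. Call a point of $\partial D$ a \emph{node} if it lies in at least three tiles or has nontrivial stabilizer. The \emph{sides} are the components of $\partial D$ minus the nodes. So, if $D\cap\gamma D$ is a nondegenerate segment, its interior is one side, unless $\Gamma$ contains the half-turn exchanging $o$ and $\gamma o$. In that case the center of the half-turn cuts it into two sides.

The sides project radially to disjoint arcs in $C_m=C_1/\Gamma_o$. The element $\gamma^{-1}$ takes $D\cap\gamma D$ to $D\cap\gamma^{-1}D$. On this segment it agrees with $\gamma^{-1}\rho$, where $\rho$ is the reflection in the bisector of $o$ and $\gamma o$. But $\gamma^{-1}\rho$ reverses orientation and fixes $o$. Hence the side pairings preserve distance to $o$, and pair the arcs by orientation reversing isometries. No arc is paired with itself, since an element flipping a side would fix a point of it.

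Circling a node $x$ in the tessellation traces out a cycle $v$, with $k(v)|\Gamma_x|$ tiles meeting at $x$. Label this cycle by $|\Gamma_x|$, and label all cycles that do not come from nodes by $\infty$. This defines the diagram $\Delta(\Gamma)$ on $C_m$. Its graph is the cut locus of the base point in $\Gamma\backslash\HH^2$.

\begin{theorem}[Classification of discrete groups]\label{thm: classification}
For each $m\geq1$, the map $\Gamma\mapsto\Delta(\Gamma)$ is a bijection from the set of discrete subgroups of $G$ with $|\Gamma_o|=m$ onto the set of admissible diagrams on $C_m$.
\end{theorem}

We write $\Delta\mapsto\Gamma(\Delta)$ for the inverse. The main point of the proof is to recover the distances from $o$ to the nodes.

\subsection{Solving for the radii}

We encode a radius $r\in(0,\infty]$ by $u=-\log\tanh(r/2)\in[0,\infty)$. For $\theta\in(0,\pi)$, consider the triangle with vertices $0$, $e^{-u}$ and $e^{-u'+i\theta}$. Moving the second vertex to $0$ by a M\"obius map shows, as in \cite[\S2]{BS}, that the angle there is
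\[\omega_\theta(u,u')=f_\theta(u-u')-f_\theta(-u-u'),\qquad f_\theta(s):=-\arg(1-e^{s+i\theta}).\]
The function $f_\theta$ increases from $0$ to $\pi-\theta$, and satisfies
\[f_\theta(s)+f_\theta(-s)=\pi-\theta,\qquad f_\theta'(s)=\frac{\sin\theta}{2\cosh s-2\cos\theta}.\]
For $s>0$ we also have $f_\theta(-s)=\sum_{j\geq1}e^{-js}\sin(j\theta)/j\leq\theta/s$. The following properties are then immediate.

\begin{fact}\label{fact: angles}
For $u,u'\geq0$:
\begin{enumerate}
\item[(a)] $\omega_\theta(u,u')$ is nonincreasing in $u'$, and $\omega_\theta(u+c,u'+c)>\omega_\theta(u,u')$ for $c>0$;
\item[(b)] $\omega_\theta(u,u')+\omega_\theta(u',u)=\pi-\theta-2f_\theta(-u-u')$;
\item[(c)] $0\leq\omega_\theta(u,u')\leq2uf_\theta'(0)$.
\end{enumerate}
\end{fact}

Let $u\geq0$ be a function on the vertices of a diagram. We regard it as a function on ends, equal to $0$ on the ideal ones. For a vertex $v$, let $\Omega_v(u)$ be the sum, over the ends at $v$, of $\omega_{\theta_e}(u(v),u')$, where $e$ is the corresponding edge and $u'$ is the value at its other end. Say that $u$ \emph{decays} if $\{u>s\}$ is finite for each $s>0$.

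\begin{proposition}[The radii]\label{prop: radii}
On an admissible diagram there is a unique decaying function $u$ such that
\begin{equation}\label{eq: angle sum}
\Omega_v(u)=\pi/n(v)\quad\text{for every vertex }v.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $u,\tilde u$ are decaying solutions and $c=\sup(u-\tilde u)>0$. The supremum is attained at some $v$. By Fact \ref{fact: angles}(a), each term of $\Omega_v(u)$ is larger than the corresponding term of $\Omega_v(\tilde u)$, a contradiction. This proves uniqueness.

For existence we use Perron's method, as was done for circle packings in \cite{BSt}. Let $\mathcal S$ be the set of finitely supported $u\geq0$ with $\Omega_v(u)\leq\pi/n(v)$ for all $v$. It contains $0$, and is closed under taking maxima by Fact \ref{fact: angles}(a). So, $u^*:=\sup\mathcal S$ is the pointwise limit of an increasing sequence $u_j\in\mathcal S$. A priori it may take the value $\infty$.

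\medskip
\noindent\textbf{Step 1: $u^*$ decays.} Fix $s>0$ and $u\in\mathcal S$, and let $W=\{u>s\}$. An edge with both ends in $W$ contributes at least $\pi-\theta_e-2\theta_e/s$ to $\sum_W\Omega_v(u)$. An edge with one end in $W$ contributes at least $f_{\theta_e}(0)-f_{\theta_e}(-s)$, which is at least half as much. Since $\sum\theta_e\leq\pi$, we get
\[\sum_{v\in W}\Big(\frac{k(v)}2-\frac1{n(v)}\Big)\leq1+\frac2s.\]
By \eqref{eq: sixth}, it follows that $\{u^*>s\}$ contains only finitely many vertices other than leaves labelled $2$.

Two such leaves cannot be adjacent, by (A1). So only finitely many of them are adjacent to a vertex where $u^*>s/2$. If $v$ is any other leaf labelled $2$ with $u^*(v)>s$, and $e$ is its edge, then for large $j$
\[\pi/2\geq\Omega_v(u_j)\geq f_{\theta_e}(s/2)-f_{\theta_e}(-s)\geq\pi-\theta_e(1+3/s).\]
This bounds $\theta_e$ from below, so there are finitely many of these leaves too.

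\medskip
\noindent\textbf{Step 2: $u^*$ is finite.} By Step 1, the set $W=\{u^*=\infty\}$ is finite. As $j\to\infty$, the contribution of each edge of $E(W)$ to $\sum_W\Omega_v(u_j)$ tends to $\pi-\theta_e$, whether it has one or two ends in $W$. Hence $\sum_{E(W)}(\pi-\theta_e)\leq\sum_W\pi/n(v)$, and Lemma \ref{lem: inequalities} shows that $W$ is empty.

\medskip
\noindent\textbf{Step 3: $u^*$ is a solution.} By continuity, $\Omega_v(u^*)\leq\pi/n(v)$. If the inequality is strict at $v$, raise the value of $u_j$ at $v$ to $u^*(v)+\epsilon$. For small $\epsilon$ and large $j$, the inequality at $v$ still holds, and the angle sums at other vertices do not increase. The new function lies in $\mathcal S$, contrary to the definition of $u^*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: classification}}

Let $\Gamma$ be discrete, and let $u$ encode the distances from $o$ to the nodes. It decays, because the tessellation is locally finite. Cone each side to $o$. Each end at a vertex $v$ accounts for two triangle angles at the corresponding point of $\Gamma\backslash\HH^2$, where the total angle is $2\pi/n(v)$. So, $u$ satisfies \eqref{eq: angle sum}. Condition (A2) follows from $\omega_\theta<\pi-\theta$. If $\Delta(\Gamma)$ is full, adding up the triangles shows that $\Gamma\backslash\HH^2$ has area $-2\pi\chi$, which gives (A1).

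By Proposition \ref{prop: radii}, the diagram determines $u$. It therefore determines $D$ and its side pairings, which together with $\Gamma_o$ generate $\Gamma$. This proves injectivity.

Now let $\Delta$ be admissible, and let $u$ be its solution, which is positive on vertices by Fact \ref{fact: angles}(c). Lift the arcs to $C_1$. Over each lifted arc, draw the geodesic segment whose endpoints have the radii given by $u$, these being infinite at ideal ends. In the Klein model, a segment with visual angle $\theta$ whose endpoints have norm at least $\kappa$ stays at distance at least $\kappa\cos(\theta/2)$ from the origin. Since $\sum\theta_e<\infty$ and $u$ decays, the segments form a locally finite family in $\HH^2$. Each finite endpoint is shared with the segment over the adjacent arc. So the segments form the boundary of a closed region $P$ that is star-shaped about $o$.

Take the quotient of $P$ by the rotation through $2\pi/m$, and glue the segments in pairs as $\Delta$ prescribes. By \eqref{eq: angle sum}, the result is an oriented hyperbolic orbifold $X$, with angle $2\pi/n(v)$ at each vertex $v$ and angle $2\pi/m$ at the image $p$ of $o$. The gluing preserves $d(o,\cdot)$, which therefore descends to a proper function on $X$ that is $1$-Lipschitz for the path metric. It follows that $X$ is complete, and that this function is $d_X(p,\cdot)$.

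By completeness, $X=\Gamma\backslash\HH^2$ for a discrete group $\Gamma$, with quotient map extending $P\to X$; see \cite[Ch.~13]{Ra}. The polygon $D$ of $\Gamma$ is the set of points whose distance to $o$ equals the distance of their image to $p$. Hence $P\subset D$. Since $P$ surjects onto $X$, and an interior point of $D$ is equivalent to other points of $D$ only under $\Gamma_o$, we have $P=D$. The nodes are exactly the points over the vertices of $\Delta$, since each vertex has $k(v)\geq3$ or $n(v)\geq2$. So $\Delta(\Gamma)=\Delta$. \qed

\section{Chabauty limits}\label{sec: limits}

Let $\Sub^\circ(G)$ be the set of discrete groups with $\Gamma_o=1$. It is open in $\Sub(G)$, and every discrete group is a limit of its conjugates in $\Sub^\circ(G)$. Here we determine all limits of sequences in $\Sub^\circ(G)$.

\subsection{Degenerate diagrams and the statement}

A leaf with finite label $n$ in a diagram $\Delta$ on $C_1$ is \emph{saturated} if its edge $e$ has length $\pi-\pi/n$. The other edges then lie in an arc of length $2\pi/n$, so they project to edges on $C_n$. These form the \emph{reduction} $\Delta^\flat$. The remaining cycles keep their labels, although one of them may lose an end of $e$. If this produces a cycle of valence $2$ labelled $1$, we merge its two edges into one. Reduction preserves fullness and $\chi$. A diagram with two saturated leaves is full with $\chi\geq0$, so if $\Delta^\flat$ is admissible then the saturated leaf is unique.

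A diagram on $C_1$ is \emph{cylindrical} if it consists of one edge of length $\pi$ and two cusps. It is \emph{dihedral} if it is full with $\chi=0$, and has one cusp and two cone points, both labelled $2$.

As in \cite{BLL}, let $K(q)$ be the group of rotations about $q$, let $N(\xi)$ be the group of parabolics fixing $\xi$, and let $A(\alpha)$ and $A'(\alpha)$ be the group of translations along a geodesic $\alpha$ and the full stabilizer of $\alpha$. For $\phi\in C_1$ and $\lambda\in[-1,1]$, set
\[L(\phi,\lambda)=\begin{cases}K(q)&\lambda=-e^{-2s},\\ N(e^{i\phi})&\lambda=0,\\ A(\alpha)&\lambda=e^{-2s}.\end{cases}\]
Here $q$ is the point at distance $s$ from $o$ in the direction $\phi$, and $\alpha$ is the geodesic through $q$ perpendicular to that direction. Also set $L'(\phi,\lambda)=A'(\alpha)$ for $\lambda>0$, and $L'(\phi,0)=N(e^{i\phi})$.

Suppose that an admissible diagram on $C_1$ has a \emph{long edge}, meaning an edge with $\theta_e>3\pi/4$. The complement of its two arcs consists of two \emph{gaps}, one at each end. These are closed intervals, possibly points, with antipodal midpoints. A \emph{fork} is either a vertex of valence $3$ labelled $1$ whose other two edges end in leaves labelled $2$, or a vertex of valence $2$ labelled $2$ whose other edge ends in a leaf labelled $2$. We assign to the diagram a \emph{type} and \emph{parameters} $(\phi,\lambda)$ as follows.
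\begin{description}
\item[Type $K$.] One end of the long edge is a leaf with finite label $n$, located at $\phi$, and the other gap has length $g$. Set $\lambda=-(2\pi/ng)^2$.
\item[Type $A'$.] One end is at a fork, and its gap has length $b$ and midpoint $\phi$. The other gap has length $g$. Set $\lambda=b/(b+2g)$.
\item[Type $A$.] Neither of the above holds. The gaps have lengths $b\leq g$, and $\phi$ is the midpoint of the first. Set $\lambda=b/g$.
\end{description}
By (A1), at most one end is a leaf with finite label or a fork. By (A2), $\lambda\geq-1$.

\begin{theorem}[Limits in coordinates]\label{thm: limits}
Let $\Gamma_i\in\Sub^\circ(G)$, and suppose that $\Delta_i:=\Delta(\Gamma_i)$ converges to $\Delta$. Then exactly one of the following holds.
\begin{enumerate}
\item $\Delta$ is admissible, and $\Gamma_i\to\Gamma(\Delta)$.
\item $\Delta$ has a saturated leaf, $\Delta^\flat$ is admissible, and $\Gamma_i\to\Gamma(\Delta^\flat)$.
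\item $\Delta$ is dihedral, and $\Gamma_i\to L'(\phi,1)$, where $\phi$ is any corner of the cusp.
\item $\Delta$ is cylindrical. Along any subsequence on which $\Delta_i$ has constant type and its parameters converge to $(\phi,\lambda)$, the groups $\Gamma_i$ converge to $L'(\phi,\lambda)$ in type $A'$, and to $L(\phi,\lambda)$ in the other two types.
\end{enumerate}
In particular, $\Gamma\mapsto\Delta(\Gamma)$ is a homeomorphism from $\Sub^\circ(G)$ onto the space of admissible diagrams on $C_1$.
\end{theorem}

\subsection{Discrete limits}

\begin{lemma}[Recognizing cusps]\label{lem: cusps}
In the setting of Theorem \ref{thm: limits}, let $v$ be a cycle of $\Delta$. If the radii of all the ends approximating those of $v$ tend to infinity, then $v$ is a cusp.
\end{lemma}

\begin{proof}
Suppose that these ends are the outgoing ends of a simple tree with $j$ vertices. Summing \eqref{eq: angle sum} over the tree gives $\pi(j-1)+\pi/n_i(v)$. Each of its $j-1$ edges contributes less than $\pi$, while the outgoing ends contribute $o(1)$ by Fact \ref{fact: angles}(c). So $n_i(v)\to\infty$.
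\end{proof}

\begin{proposition}\label{prop: discrete limits}
In the setting of Theorem \ref{thm: limits}, suppose that $\Gamma_i$ converges to a discrete group $H$. If $H_o=1$ then $\Delta=\Delta(H)$. Otherwise, $\Delta$ has a saturated leaf labelled $|H_o|$, and $\Delta^\flat=\Delta(H)$.
\end{proposition}

\begin{proof}
Since $H$ is discrete, some neighborhood of the identity meets $\Gamma_i$ trivially for all large $i$, see \cite[\S3.4]{BLL}. So each $\gamma\in H$ is the limit of elements $\gamma_i\in\Gamma_i$ that are unique for large $i$, and any given relation in $H$ eventually holds among these elements.

Let $D_i$ and $D$ be the polygons of $\Gamma_i$ and $H$. If $H_o=1$, set $D^*=D$. If $|H_o|=n\geq2$, then $H_o$ is approximated by rotation groups of order $n$ about points $q_i\to o$, with $q_i\neq o$. Passing to a subsequence, assume that the direction of $q_i$ tends to $\phi$. These rotations confine $D_i$ to a sector of angle $2\pi/n$ at $q_i$, bisected by the ray through $o$. Let $D^*$ be the intersection of $D$ with the limiting sector.

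In either case $D_i\to D^*$. The tiles $\gamma_iD_i$ converge to the tiles $\gamma D^*$ of a tessellation, in which we define nodes and sides as before. A tile $\gamma_iD_i$ that meets $B(o,R)$ has $d(o,\gamma_io)\leq2R$, so only boundedly many tiles meet any compact set.

\medskip
\noindent\textbf{Step 1: edges.} Suppose that $D^*\cap\gamma D^*$ is a nondegenerate segment. Near an interior point of it, the only tiles present for large $i$ are $D_i$ and $\gamma_iD_i$. Hence $D_i\cap\gamma_iD_i$ converges to this segment. It is cut in two exactly when the limit is, since $\gamma_i$ is a half-turn exactly when $\gamma$ is. If $\gamma\notin H_o$, the segments lie on lines that stay away from $o$, so their arcs converge. If $\gamma\in H_o$, the segment is one of the two sides of the sector. The two corresponding arcs converge to $(\phi-\pi+\pi/n,\phi)$ and $(\phi,\phi+\pi-\pi/n)$.

Conversely, a side of $D_i$ with visual angle at least $\epsilon$ lies on the bisector of $o$ and $\gamma_io$ for some bounded sequence $\gamma_i$. Along a subsequence $\gamma_i\to\gamma$, and $D^*\cap\gamma D^*$ is nondegenerate. So the edges of $\Delta$ correspond exactly to the pairs of sides of $D^*$.

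\medskip
\noindent\textbf{Step 2: labels.} Let $x$ be a node of $D^*$, let $v$ be its cycle, and let $j$ be the number of tiles at $x$. The group $H_x$ is approximated by a rotation group $Z_i<\Gamma_i$ of the same order, with center $x_i\to x$. Take a ball $B$ about $x_i$ of small fixed radius. For large $i$, it meets exactly $j$ tiles, each in a convex set, and any element of $\Gamma_i$ that identifies two of its points or fixes one lies in $Z_i$.

The tile boundaries in $B$ form a graph with $j$ endpoints on $\partial B$. This graph is a forest, since no tile is contained in $B$. A forest with $c$ components and $j$ such endpoints cuts $B$ into $j-c+1$ regions, so $c=1$. The quotient by $Z_i$ gives a simple tree labelled $|H_x|$, whose outgoing ends approximate those of $v$. Thus $n(v)=|H_x|$. Every cycle that does not come from a node is a cusp, by Lemma \ref{lem: cusps}.

\medskip
This finishes the proof when $H_o=1$. Otherwise, the node $o$ gives a saturated leaf. The image of $\partial D^*$ in $H\backslash\HH^2$ is the cut locus, together with one radial slit that runs from the base point to the cut locus or to infinity. Deleting the slit is precisely the operation of reduction.
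\end{proof}

\subsection{The model}

\begin{proof}[Proof of Theorem \ref{thm: limits}]
The four conditions on $\Delta$ are mutually exclusive. Since $\Sub(G)$ is compact, it is enough to show that every subsequential limit $H$ of $(\Gamma_i)$ is as stated. If $H$ is discrete, this follows from Proposition \ref{prop: discrete limits} and Theorem \ref{thm: classification}. If not, it is Proposition \ref{prop: nondiscrete} in the appendix. The last assertion now follows from Lemma \ref{lem: compactness}, since the limit lies in $\Sub^\circ(G)$ only in the first case.
\end{proof}

\begin{corollary}[A model for $\Sub(G)$]\label{cor: model}
The space $\Sub(G)$ is the union of three closed sets.
\begin{enumerate}
\item The closure of $\Sub^\circ(G)$. Its points are the admissible diagrams on the circles $C_m$, $m\geq1$, and the groups $L(\phi,\lambda)$ and $L'(\phi,\lambda)$. Its topology is the unique compact metrizable one in which the admissible diagrams on $C_1$ are dense and converge by the rules of Theorem \ref{thm: limits}.
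\item A closed annulus, attached along one boundary component to the circle of groups $L(\phi,0)$.
\item The isolated point $G$.
\end{enumerate}
\end{corollary}

\begin{proof}
The groups $L$ and $L'$ are limits of cyclic or dihedral groups, and by Theorem \ref{thm: limits} there are no other non-discrete limits. A compact metrizable topology is determined by the limits of sequences from a dense subset. This gives the first part. By the classification in \cite[\S2]{BLL}, the remaining proper closed subgroups are those that properly contain some $N(\xi)$ and fix $\xi$. It is shown there that, with the groups $N(\xi)$, they form a closed annulus that has the circle of groups $N(\xi)$ as a boundary component.
\end{proof}

\section{Triangulating the closure of $\Sub_S(G)$}\label{sec: triangulation}

We use the existence of semialgebraic quotients \cite{Br} and the triangulation theorem for semialgebraic sets, see \cite[Ch.~8 and 10]{vdD}, in the following form.

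\begin{fact}\label{fact: semialgebraic}
Let $q$ be a continuous map from a compact semialgebraic set $Z$ onto a Hausdorff space $M$, and suppose that the relation $q(z)=q(z')$ is semialgebraic. Then $M$ is homeomorphic to a finite simplicial complex, in which any given closed subset with semialgebraic preimage is a subcomplex.
\end{fact}

\begin{theorem}\label{thm: triangulation}
For every orientable hyperbolizable $2$-orbifold $S$ of finite type, $\overline{\Sub_S(G)}$ is homeomorphic to a finite simplicial complex, with $\partial\Sub_S(G)$ a subcomplex.
\end{theorem}

\begin{proof}
The groups in $\Sub_S(G)\cap\Sub^\circ(G)$ are dense in $\Sub_S(G)$. Their diagrams are full \cite[Ch.~10]{Be}, have a fixed Euler characteristic, and have labels in a fixed finite set. By \eqref{eq: sixth}, only finitely many combinatorial patterns occur. The admissible diagrams with a given pattern are parametrized by the lengths of the edges and the position in $[0,2\pi]$ of one corner, subject to linear equations and inequalities. Adjoin as further coordinates the parameters $(\phi,\lambda)$, which are bounded semialgebraic functions; set them to zero when there is no long edge. Let $Z$ be the disjoint union, over all patterns, of the closures of the resulting sets.

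If a sequence of parameter points converges in $Z$, then the diagrams converge, and the limit is obtained by collapsing the edges whose lengths vanish. If the limit is cylindrical, the type is eventually constant and the parameters converge. So by Theorem \ref{thm: limits}, the parametrization extends to a continuous surjection $q:Z\to\overline{\Sub_S(G)}$.

Partition $Z$ according to which lengths vanish and which leaves are saturated. On each of these finitely many semialgebraic pieces, $q(z)$ is given by the limit diagram, its reduction, or one of the formulas $L,L'$, with data that are linear in the coordinates. Equality of two such diagrams or groups is a semialgebraic condition, and so is membership in $\Sub_S(G)$. Finally, $\Sub_S(G)$ is a manifold \cite[\S4.1]{BLL}, so it is open in its closure. Now apply Fact \ref{fact: semialgebraic}.
\end{proof}

\section{Local connectivity}\label{sec: local}

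From here to the end of \S\ref{sec: planar}, all diagrams are on $C_1$.

\subsection{Collapse and erosion}

Let $Y\subset\GG(\Delta)$ be a \emph{subgraph}, that is, a union of edges together with the vertices at their ends. We describe two paths of diagrams that remove $Y$.

If $Y$ has finitely many edges and length less than $\pi$, we can \emph{collapse} it, by scaling its arcs linearly down to zero while rescaling the circle to have length $2\pi$. When $Y$ is short, the other arcs move by at most a constant times its length. By (C2), a simple tree collapses to a vertex with the same label. A connected subgraph that contains a circuit or two cone points collapses to one or more cusps.

If $Y$ has no compact component, we can \emph{erode} it. For $x\in Y$, let the \emph{height} $h_Y(x)\in(0,\pi]$ be the infimal length of a path in $Y$ that starts at $x$ and leaves every compact set. On an edge $e$ with arclength coordinate $s$,
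\begin{equation}\label{eq: height}
h_Y=\min\{h_1+s,\ h_2+\theta_e-s\},
\end{equation}
where $h_1,h_2$ are the heights of the ends, and an ideal end has height $0$. At time $t\in[0,\pi]$, delete from the arcs all points with $h_Y\leq t$. By \eqref{eq: height}, each edge of $Y$ is shortened or disappears. A vertex of height at most $t$ loses an edge entirely, so its cycle is broken. No new cycles appear, and the surviving ones keep their labels. This path is continuous. Indeed, the arcs move continuously, a vertex present at time $t$ is present at nearby times, and ideal ends stay ideal.

\subsection{Short paths}

The cusps of $\Delta(\Gamma)$ correspond to the conjugacy classes of maximal parabolic subgroups of $\Gamma$. A generator is the product of the side pairings around the cycle \cite[\S\S9.3--9.4]{Be}.

\begin{theorem}\label{thm: local}
A discrete group has arbitrarily small connected neighborhoods in $\Sub(G)$ if and only if it contains no parabolic element. The subspace of torsion-free discrete groups is locally path connected.
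\end{theorem}

\begin{proof}
After a conjugation, assume that the group $\Gamma$ lies in $\Sub^\circ(G)$, and let $\Delta=\Delta(\Gamma)$.

Suppose that $\Delta$ has a cusp, with parabolic generator $\gamma$. Each group $\Gamma'$ in a small neighborhood $U$ of $\Gamma$ is discrete and has a unique element $\gamma'$ near $\gamma$, which depends continuously on $\Gamma'$. An elliptic $\gamma'$ has finite order, so $|\mathrm{tr}\,\gamma'|$ takes only countably many values below $2$. Hence $\gamma'$ is never elliptic on the component of $\Gamma$ in $U$. On the other hand, relabelling the cusp by a large integer gives admissible diagrams converging to $\Delta$, and for these $\gamma'$ is elliptic. So $U$ contains no connected neighborhood of $\Gamma$.

Now let $\Delta_i\to\Delta$, and assume either that $\Delta$ has no cusps, or that none of these diagrams has a cone point. For the remaining assertions, it suffices to join a subsequence of the $\Delta_i$ to $\Delta$ by paths that shrink to $\Delta$, and that have no cone points in the second case.

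Choose a finite set $F$ of edges of $\Delta$, and let $Y$ be the subgraph formed by the other edges. Only finitely many components of $Y$ are compact. Adding them to $F$, we may assume that there are none. Let $V_F$ be the set of vertices all of whose ends belong to $F$. For large $i$, let $F_i$ be the set of edges of $\Delta_i$ that approximate $F$, and let $Y_i$ be the subgraph formed by the other edges. The vertices of $V_F$ are approximated by short simple trees, each of which is a single vertex or a component of $Y_i$.

\begin{claim}\label{claim: short}
Fix $\eta>0$. For large $i$, every other compact component of $Y_i$ contains a connected subgraph of length at most $\eta$ that includes a circuit or two cone points.
\end{claim}

\begin{proof}
Suppose that components $Q_i$ violate this for infinitely many $i$. Being connected and of length at most $\pi$, they have $\eta/10$-nets of bounded size. Their cone points are $\eta$-separated, hence bounded in number. Loops of length at most $\eta$ are null-homotopic, so every loop is homotopic to a concatenation of chosen shortest paths between net points. Thus the first Betti number is bounded too. A vertex of valence at most $2$ in $Q_i$ is a cone point or meets $F_i$. It follows that $Q_i$ has boundedly many edges.

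Pass to a subsequence in which the combinatorics of $Q_i$ is constant and each edge converges or shrinks away. Each vertex of $Q_i$ lies in a maximal connected union of shrinking edges, possibly a point, and by assumption this is a simple tree. Its outgoing ends converge to a cycle of $\Delta$. Under either of our two hypotheses, that cycle is a vertex. If no edge of $Q_i$ survives, then $Q_i$ is the tree of a vertex in $V_F$. Otherwise the surviving edges converge to a compact component of $Y$. Both are excluded.
\end{proof}

We now join $\Delta_i$ to $\Delta$ in four stages.
\begin{enumerate}
\item Collapse the simple trees approximating $V_F$, and one subgraph from Claim \ref{claim: short} in each of the other compact components of $Y_i$. There are at most $2|F|+1$ such components. What is left of $Y_i$ has no compact component.
\item Erode what is left of $Y_i$. We get a finite diagram whose edges are close to those of $F$. For large $i$ its vertices correspond to $V_F$, with the same labels, by (C2) and our hypotheses.
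\item Move the endpoints of the arcs linearly to those of $F$, labelling by $\infty$ any cycle that is not one of these vertices.
\item Run the erosion of $Y$ in $\Delta$ backwards.
\end{enumerate}
Now let $F$ exhaust the edges of $\Delta$, let $\eta(|F|+1)\to0$, and take $i$ large in terms of both. Along these paths, the edges of $F$ move by amounts tending to $0$, and all other edges have lengths tending to $0$. A given cycle $v$ of $\Delta$ eventually has all its ends in $F$. If it is a vertex, it is represented by a simple tree with the right label throughout. If it is a cusp, we are in the second case, so $n_i(v)=\infty$ for large $i$, and none of the stages creates a simple tree for it.

Hence any sequence of diagrams chosen from these paths converges to $\Delta$. By Lemma \ref{lem: compactness} and Theorem \ref{thm: limits}, the paths are eventually paths of groups, and they shrink to $\Gamma$.
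\end{proof}

\section{Plane domains}\label{sec: planar}

Call a diagram \emph{planar} if it has no cone points and no two of its edges are linked on the circle. Let $\PP$ be the set of planar diagrams, which is closed under limits, and let $\PP^\circ$ be the set of admissible ones. The surface $\Gamma\backslash\HH^2$ is built from a disk by attaching a band for each edge and filling in the vertices. So $\PP^\circ$ corresponds to the torsion-free discrete groups of genus zero.

In a planar diagram, deleting an edge separates its two ends. Hence the graph is a forest, and its vertices have valence at least $3$. In particular it has no compact component. A full planar diagram has $\chi=2-c$, where $c$ is the number of cusps, so $\PP\setminus\PP^\circ$ consists of the cylindrical diagrams.

\subsection{Continuity of erosion}

For $\Delta\in\PP$, let $h$ be the height function of the whole graph, and let $\Delta^t$ be the erosion at time $t$. Pull $h$ back to the arcs and the corners of vertices, and extend it by zero to the rest of $C_1$. Moving along the circle towards a point of the latter kind traces a path that leaves every compact subset of the graph. So $h$ is $1$-Lipschitz on $C_1$, and it vanishes somewhere.

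\begin{lemma}\label{lem: height}
For planar diagrams, the following hold.
\begin{enumerate}
\item[(a)] The set $\{h>t\}$ meets at most $7\pi/t$ edges.
\item[(b)] If $\Delta_i\to\Delta$, then $h_i\to h$ uniformly on $C_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Orient each tree away from a root, and choose a preferred outgoing edge at every vertex. From each non-preferred outgoing edge, continue along preferred edges for as long as possible. These paths share no edges, each leaves every compact set, and at least $k(v)-2$ of them start at $v$. Hence
\[\sum_v(k(v)-2)h(v)\leq\pi.\]
So at most $6\pi/t$ ends lie at vertices of height at least $t/2$. By \eqref{eq: height}, an edge that meets $\{h>t\}$ has such an end or is longer than $t$. This proves (a).

For (b), pass to a subsequence with a uniform limit $h^*$. It descends to a $1$-Lipschitz function on $\GG(\Delta)$. A ball of radius less than $h(x)$ about a point $x\in\GG(\Delta)$ is a compact tree, and by (C1) and (C2) it is approximated by compact balls in $\GG(\Delta_i)$. So $h^*\geq h$.

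Fix $t>0$. By (a), we may assume that each edge meeting $\{h_i>t/2\}$ converges or shrinks away, there being boundedly many. Suppose that $h^*(x)\geq t$ and that $x$ lies in none of the limit arcs. Then $x$ is a limit of corners of vertices of $\Delta_i$. The connected union of shrinking edges through such a vertex has height more than $t/2$, so has no ideal ends. It is therefore a simple tree labelled $1$, and $x$ is a corner of a vertex of $\Delta$. Thus $\{h^*\geq t\}$ projects to a compact subset of $\GG(\Delta)$. It follows that $h^*$ vanishes wherever $h$ does, and tends to $0$ along every path that leaves all compact sets. Being $1$-Lipschitz, it satisfies $h^*\leq h$.
\end{proof}

A planar diagram is determined by its edges and by $h$, since its vertices are the cycles of positive height. So by Lemmas \ref{lem: compactness} and \ref{lem: height}, convergence in $\PP$ amounts to (C1) together with uniform convergence of $h$. This makes $\PP$ a compact metrizable space. The erosion $(\Delta,t)\mapsto\Delta^t$ is continuous on $\PP\times[0,\pi]$: condition (C1) follows from \eqref{eq: height}, the simple tree approximating a vertex of height greater than $t$ survives, and erosion creates no new simple trees.

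Let $\PP_N$ be the set of planar diagrams with at most $N$ edges. It has finitely many combinatorial patterns, each parametrized by a bounded polyhedral set of endpoints. As in \S\ref{sec: triangulation}, the parametrizations extend to the closures and Fact \ref{fact: semialgebraic} applies. So $\PP_N$ is a finite simplicial complex, and its open subset $\PP_N\cap\PP^\circ$ is an ANR.

\subsection{The Hilbert cube}

We use two classical criteria for a compact metric space $M$. By Hanner \cite{Han}, $M$ is an ANR if for each $\epsilon$ the identity is homotopic, with tracks of diameter less than $\epsilon$, to a map that factors through an ANR. By Toru\'nczyk \cite{To}, a contractible compact ANR is a Hilbert cube if it has pairs of self-maps with disjoint images that are arbitrarily close to the identity.

\begin{theorem}\label{thm: cube}
The closure in $\Sub(G)$ of the set of torsion-free discrete groups whose quotient has genus zero is homeomorphic to the Hilbert cube.
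\end{theorem}

\begin{proof}
Let $M$ be this closure. By Theorem \ref{thm: limits}, it is the union of $\PP^\circ$ and the M\"obius band of groups $L(\phi,\lambda)$ with $\lambda\geq0$. Only type $A$ occurs.

\medskip
\noindent\textbf{Step 1: pushing off the M\"obius band.} We define $\Phi_t:M\to M$ for $t\in[0,\pi/8]$. Fix a continuous function $c:[3\pi/4,\pi]\to[0,1]$ that is $0$ at $3\pi/4$ and $1$ near $\pi$. If $\Delta\in\PP^\circ$ has no long edge, set $\Phi_t(\Delta)=\Delta^t$. Otherwise, let $e$ be the long edge. Let $g_1,g_2$ be the lengths of its gaps, and let $g_1',g_2'$ be their lengths in $\Delta^t$. Rescale the two gaps of $\Delta^t$ about their midpoints, together with their contents, so that their total length is unchanged and the first receives the fraction
\[c(\theta_e)\frac{g_1}{g_1+g_2}+(1-c(\theta_e))\frac{g_1'}{g_1'+g_2'}.\]
By planarity no edge joins the two gaps, so the result is a diagram $\Phi_t(\Delta)$. A gap that receives length $0$ becomes a cusp. Finally, for $t>0$ let $\Phi_t(L(\phi,\lambda))$ be the planar diagram with one edge whose gaps are centered at $\phi$ and $\phi+\pi$, and have lengths in the ratio $\lambda:1$ that sum to $4t$. Let $\Phi_0$ be the identity.

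Near the M\"obius band, $\Phi_t$ preserves the position and the ratio of the gaps. So by the continuity of erosion and the last case of Theorem \ref{thm: limits}, $\Phi$ is a homotopy. For $t>0$, the compact set $\Phi_t(M)$ lies in $\PP^\circ$.

\medskip
\noindent\textbf{Step 2: $M$ is a contractible ANR.} Follow $\Phi$ for a short time $t$, and then erode for a short time $s$. This homotopy has arbitrarily small tracks. By Lemma \ref{lem: height}(a), its final map factors through $\PP_N\cap\PP^\circ$ for some $N$. So $M$ is an ANR. Eroding until time $\pi$ contracts $M$ to the empty diagram.

\medskip
\noindent\textbf{Step 3: disjoint images.} Given $s>0$, choose equally spaced points $x_j\in C_1$ with spacing $\epsilon<s$. For $\Delta\in\PP$, set
\[\theta_j=\tfrac13\min\{\epsilon,\ \max(s-h(x_j),0)\}.\]
Whenever $\theta_j>0$, add to $\Delta^s$ the edge with arcs $(x_j-\theta_j,x_j)$ and $(x_j,x_j+\theta_j)$, and label its leaf $\infty$. Since $h$ is $1$-Lipschitz, the closures of these arcs lie in $\{h<s\}$, which has been eroded. We get a planar diagram $\Psi_s(\Delta)$ that depends continuously on $\Delta$, and $\Psi_s$ tends uniformly to the identity as $s\to0$.

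As $h$ vanishes somewhere, some $\theta_j$ is positive, so $\Psi_s(\Delta)$ has a cusp. The diagram $\Delta^s$ has none. Composing these two maps with $\Phi_t$, for small $t$ and much smaller $s$, gives the maps that Toru\'nczyk's criterion requires.
\end{proof}

\section{Appendix: non-discrete limits}

This appendix proves the remaining part of Theorem \ref{thm: limits}. The idea is that near $o$, the polygon of $\Gamma_i$ is that of a cyclic or dihedral subgroup, and for these everything can be computed.

\begin{proposition}\label{prop: nondiscrete}
Suppose that $\Gamma_i\in\Sub^\circ(G)$ converges to a non-discrete group $H$, and that $\Delta_i=\Delta(\Gamma_i)$ converges to $\Delta$. Then $\Delta$ is dihedral or cylindrical, and $H$ is the group specified in case 3 or case 4 of Theorem \ref{thm: limits}.
\end{proposition}

We pass to subsequences freely, and in particular assume that types are constant and parameters converge whenever they are defined. Write $D_i$ for the polygon of $\Gamma_i$.

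\subsection{The elementary subgroup}

Since $H$ is not discrete, there are nontrivial $\delta_i\in\Gamma_i$ with $\delta_i\to1$. If $\eta_i\in\Gamma_i$ is a bounded sequence, then $\eta_i\delta_i\eta_i^{-1}\to1$ too. By the Zassenhaus lemma, this element and $\delta_i$ eventually generate a nilpotent group, so they have the same fixed points. Thus $\eta_i$ eventually lies in the stabilizer $\Lambda_i<\Gamma_i$ of the fixed set of $\delta_i$. The group $\Lambda_i$ is cyclic or infinite dihedral, we have $\Lambda_i\to H$, and $D_i$ agrees with the polygon of $\Lambda_i$ on balls $B(o,R_i)$ with $R_i\to\infty$.

Let $\gamma_i$ generate the maximal cyclic subgroup containing $\delta_i$, with the least rotation angle if it is elliptic. Then $\gamma_i\to1$. Parametrize the bisector $\beta_i$ of $o$ and $\gamma_io$ by arclength, starting at the midpoint of these two points. Orient it so that it meets the fixed point or axis of $\gamma_i$ at time $-s_i\in[-\infty,0]$. The displacement formulas \cite[Theorem 7.35.1]{Be} give, for $x=\beta_i(t)$,
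\[w_i(t):=\sinh\tfrac12d(x,\gamma_i^{-1}x)=a_i\,|e^t+\mu_ie^{-t}|.\]
Here $\mu_i=0$ if $\gamma_i$ is parabolic, while if it has translation length $\ell_i$ or order $n_i$ then, respectively,
\[(a_i,\mu_i)=\big(\tfrac12\sinh(\ell_i/2)e^{s_i},\ e^{-2s_i}\big)\quad\text{or}\quad(a_i,\mu_i)=\big(\tfrac12\sin(\pi/n_i)e^{s_i},\ -e^{-2s_i}\big).\]
In all cases $a_i\to0$. Assume that $\mu_i\to\mu$, and that $-\beta_i'(0)$ converges to the direction $\psi$ at $o$. Then $\langle\gamma_i\rangle\to L(\psi,\mu)$. So $H=L(\psi,\mu)$ if the $\Lambda_i$ are cyclic, and $H=L'(\psi,\mu)$ if they are dihedral. Since $D_i$ lies between $\beta_i$ and $\gamma_i^{-1}\beta_i$, we also have the following.
\begin{enumerate}
\item[$(*)$] For each $\epsilon>0$, the directions of the points of $D_i\setminus B(o,\epsilon)$ accumulate only at $\psi$ and $\psi+\pi$.
\end{enumerate}

The points $x=\beta_i(t)$ and $\gamma_i^{-1}x$ are at the same distance $r$ from $o$, where $\cosh r=(1+o(1))\cosh t$. The angle $g_i(t)$ that they subtend satisfies
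\begin{equation}\label{eq: gap}
\sin(g_i(t)/2)=w_i(t)/\sinh r.
\end{equation}
In particular, allowing infinite values of $t_i$,
\begin{equation}\label{eq: far gap}
g_i(t_i)/4a_i\to1\ \text{ if }t_i\to+\infty,\qquad g_i(t_i)/4a_i\to|\mu|\ \text{ if }t_i\to-\infty.
\end{equation}
When $D_i$ has a side on $\beta_i$, denote its endpoints by $\beta_i(t_i^-)$ and $\beta_i(t_i^+)$, where $t_i^-<t_i^+$. We call these the \emph{inner} and \emph{outer} ends of the corresponding edge.

\subsection{Proof of Proposition \ref{prop: nondiscrete}}

\noindent\emph{Case 1: the $\Lambda_i$ are cyclic, or $\mu=0$.} Here $H=L(\psi,\mu)$, and $D_i$ agrees with the polygon of $\langle\gamma_i\rangle$ on larger and larger balls. So $t_i^+\to\infty$. If $\mu<0$, the inner end is the fixed point of $\gamma_i$, and otherwise $t_i^-\to-\infty$. By \eqref{eq: far gap}, both gaps shrink, the inner one to $\psi$. The limit $\Delta$ has one edge of length $\pi$, and its leaves are cusps by Lemma \ref{lem: cusps} or because $n_i\to\infty$. So $\Delta$ is cylindrical.

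In type $K$, the element $\gamma_i$ is elliptic and the leaf is the inner end. By \eqref{eq: far gap}, $\lambda_i$ is asymptotic to $-(\pi/2n_ia_i)^2$, which tends to $\mu$. In type $A'$, the relation around the fork writes $\gamma_i$ as a product of two half-turns, one of them centered at a leaf of the fork. So $\Lambda_i$ is dihedral and $\mu=0$. That leaf lies on the axis, so the fork is at the inner end, and \eqref{eq: far gap} gives $\lambda_i\to0$. In type $A$ we must have $\mu\geq0$, and \eqref{eq: far gap} gives $\lambda_i\to\mu$. In each type $\phi=\psi$, except possibly when $\mu=1$. In that case $\phi\equiv\psi$ modulo $\pi$, which gives the same group.

\medskip

In the remaining cases $\Lambda_i$ is dihedral and $\mu>0$, so $H=L'(\psi,\mu)$. The quotient $\Lambda_i\backslash\HH^2$ is a plane with two cone points, and the cut locus does not separate it. So each component of the graph of $\Delta(\Lambda_i)$ is a tree with exactly one ideal end. There are two possibilities. Either the graph consists of two edges, each joining a leaf labelled $2$ to an ideal end, or it consists of a fork and one edge, the \emph{stem}, joining the fork to an ideal end. The stem is the edge paired by $\gamma_i$.

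Let $d_i$ be the distance from $o$ to the axis, so that $d_i-s_i\to0$. If $d_i=0$ there is no stem. Otherwise, the orbit $\Lambda_io$ consists of two rows of points at heights $\pm d_i$ above the axis, each of period $\ell_i$. In Fermi coordinates, points at heights $y,y'$ whose feet are $z$ apart have $\cosh(\text{distance})=\cosh y\cosh y'\cosh z-\sinh y\sinh y'$. Apply this to $\beta_i(t)$, which has height $y=t+s_i$. We find that it lies in the polygon of $\Lambda_i$ if $\tanh y\tanh d_i\geq\sinh^2(\ell_i/4)$, and does not if $y<0$. In particular, $t_i^-\geq-s_i$.

\medskip
\noindent\emph{Case 2: $0<\mu<1$.} Write $\mu=e^{-2s}$. By the previous paragraph there is a stem, and $t_i^-+s_i\to0$. So the fork stays at bounded distance from $o$, and is part of $\Delta_i$. By \eqref{eq: gap} and \eqref{eq: far gap}, the inner and outer gaps have lengths
\[b_i\sim\frac{2\sinh(\ell_i/2)}{\sinh s},\qquad g_i\sim2\sinh(\ell_i/2)\,e^s.\]
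Both tend to zero. The fork collapses to a cusp at $\psi$, and the outer end gives a cusp by Lemma \ref{lem: cusps}. Hence $\Delta$ is cylindrical, the type is $A'$, and $\lambda_i\to(1+2e^s\sinh s)^{-1}=\mu$.

\medskip
\noindent\emph{Case 3: $\mu=1$.} By $(*)$, the edges of $\Delta_i$ that come from $\Delta(\Lambda_i)$, of which there are at most three, fill the circle up to a set whose measure tends to zero. So $\Delta$ is full and consists of their limits. The cone points on the boundary of the polygon of $\Lambda_i$ tend to $o$.

Suppose first that the stem survives in the limit. Then $(*)$ and $t_i^-\geq-s_i$ force $t_i^-\to0$, so the fork is part of $\Delta_i$. The outer end of the stem converges to a leaf at $\psi+\pi$, which is a cusp by Lemma \ref{lem: cusps}. If some edge of the fork survives, then $\Delta$ is dihedral, and $H=L'(\psi+\pi,1)$ as required. If not, $\Delta$ is cylindrical and the type is $A'$. In this case \eqref{eq: gap} gives $\sin(b_i/2)\geq\sinh(\ell_i/2)/\sinh r_i$ with $r_i\to0$, while $g_i\sim2\sinh(\ell_i/2)$. So $\lambda_i\to1$ and $\phi=\psi$.

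Finally, suppose that the stem is absent or shrinks away. The other edges end in leaves labelled $2$, so are shorter than $\pi/2$ by (A2). There must then be two of them, and both have limiting length $\pi/2$. The remaining cycle $v$ of $\Delta$ has two antipodal corners. If $n_i(v)$ were finite, $\Delta_i$ would be full with $\chi=1/n_i(v)>0$. So $v$ is a cusp and $\Delta$ is dihedral. The sides over the two edges lie on lines through cone points that tend to $o$. Hence the distance from $o$ to $\partial D_i$ tends to zero, locally uniformly, in all directions other than the corners of $v$. But $D_i$ contains points at distance $1$ from $o$. By $(*)$, the corners are $\psi$ and $\psi+\pi$, and for either of them $H=L'(\phi,1)$. \qed

\end{document}
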